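\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,centering,total={6in,8.6in}]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\MCG}{\mathrm{MCG}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}

\begin{document}

\title[Quotients with finite curve stabilisers]{Residually finite quotients of mapping class groups with finite curve stabilisers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the mapping class group of a closed surface of genus at least $3$ has an infinite residually finite quotient in which every reducible subgroup has finite image. Such quotients were previously obtained by assuming that hyperbolic groups are residually finite, an assumption that has since been refuted. We also construct an infinite, residually finite, characteristic torsion quotient of the surface group on which the mapping class group acts through a finite group of outer automorphisms. It follows that punctured mapping class groups of genus at least $3$ have infinite residually finite torsion quotients.
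\end{abstract}

\maketitle

\section{Introduction}

A subgroup of a group is \emph{separable} if it is an intersection of subgroups of finite index. Proving separability means producing finite quotients that are large on one part of a group and small on another. In hyperbolic groups this is often done by Dehn filling: one makes chosen subgroups finite, and then shows that the quotient still has many finite quotients.

For mapping class groups, the subgroups to be filled are the \emph{reducible} ones, namely those preserving a nonempty multicurve. Behrstock, Hagen, Martin and Sisto \cite{BHMS}, following \cite{DHS}, fill them one level of complexity at a time, until all of them are finite and the quotient is an infinite hyperbolic group. They deduce a positive answer to Reid's question \cite[Question 3.5]{Reid} on separability of convex-cocompact subgroups, and Wilton \cite{Wilton} deduces the congruence subgroup property. All of this assumes that the hyperbolic groups met on the way are residually finite, and a hyperbolic group that is not residually finite has now been constructed \cite{OpenAI}. Hagen and Sisto \cite{HS} avoid the assumption for certain free convex-cocompact subgroups, by using finite quotients of the associated extensions of the surface group. These come from the cubulations in \cite{MMS}, and so are tied to those particular subgroups.

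This leaves open the most basic prediction of the filling picture: that a finite quotient of the mapping class group can be arbitrarily large while the images of all reducible subgroups stay bounded. We prove it unconditionally.

Throughout, $\Sigma$ is the closed connected orientable surface of genus $g\geq3$, with fundamental group $\pi$ and mapping class group $\MCG(\Sigma)$, and $p$ is an arbitrary prime. A \emph{congruence subgroup} is one containing the kernel of $\MCG(\Sigma)\to\Out(\pi/N)$ for some characteristic subgroup $N$ of finite index.

\begin{thm}\label{thm:main}
There is a separable normal subgroup $M$ of infinite index in $\MCG(\Sigma)$ such that every reducible subgroup has finite image in $\MCG(\Sigma)/M$. One can take $M$ to be an intersection of congruence subgroups, and $\MCG(\Sigma)/M$ to be virtually residually $p$.
\end{thm}

\begin{cor}\label{cor:reducibles}
There is a congruence subgroup $K\leq \MCG(\Sigma)$ such that the subgroup generated by all reducible elements of $K$ lies in infinitely many subgroups of finite index.
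\end{cor}

By contrast, in $\mathrm{SL}_n(\Z)$ with $n\geq3$, any nontrivial power of an elementary matrix normally generates a subgroup of finite index \cite{BMS}. Quantum representations show that the analogous statement for Dehn twists is false \cite{Funar}, but at large level they are already infinite on the subgroup supported on a four-holed sphere \cite{Masbaum}. In genus at least $3$, we know of no earlier unconditional construction of an infinite quotient with finite curve stabilisers, even without residual finiteness.

The proof goes through the surface group. A \emph{subsurface subgroup} of $\pi$ is a conjugate of $\pi_1(Y)$, where $Y$ is a component of the complement of an essential simple closed curve. An element of $\pi$ is \emph{non-filling} if it lies in a subsurface subgroup.

\begin{thm}\label{thm:surface}
There is a characteristic subgroup $N\leq\pi$ such that $Q=\pi/N$ has the following properties.
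\begin{enumerate}
\item\label{item:torsion} $Q$ is an infinite, residually $p$, torsion group with trivial centre.
\item\label{item:subsurface} Every subsurface subgroup has finite image in $Q$.
\item\label{item:outer} The homomorphism $\MCG(\Sigma)\to\Out(Q)$ has finite image.
\end{enumerate}
\end{thm}

For $H\leq\MCG(\Sigma)$, let $\Gamma_H$ be the preimage of $H$ in $\Aut(\pi)$, which is an extension of $H$ by $\pi$. When $H=\MCG(\Sigma)$ this is the mapping class group of the once-punctured surface. Theorem~\ref{thm:surface} supplies finite quotients of all of these groups at once.

\begin{cor}\label{cor:torsion}
For every $H\leq\MCG(\Sigma)$, the group $\Gamma_H$ has an infinite residually finite torsion quotient in which the image of $\pi$ has finite index. The mapping class group of any finite-type orientable surface of genus at least $3$ with at least one puncture has an infinite residually finite torsion quotient.
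\end{cor}

Infinite quotients of $\pi$ in which \emph{simple} loops have finite order are studied in \cite{KS,FL,CSW}, and there are finite covers whose rational homology is not spanned by lifts of simple loops; see \cite{MP} for surfaces with free fundamental group. Non-filling loops behave differently: Boggi, Putman and Salter \cite{BPS} proved that their lifts always span the rational homology. It turns out that this depends on the coefficients.

\begin{cor}\label{cor:homology}
There are infinitely many characteristic covers $\widetilde\Sigma\to\Sigma$ of $p$-power degree such that the lifts of non-filling loops do not span $H_1(\widetilde\Sigma;\F_p)$. In particular, they do not generate $H_1(\widetilde\Sigma;\Z)$.
\end{cor}

Our method shows that a quotient is infinite without controlling any given pseudo-Anosov element. So it does not decide whether a given convex-cocompact subgroup is separable, and it does not produce hyperbolic quotients. It also gives torsion quotients only in the presence of a puncture. We ask:

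\begin{question}
Can $M$ in Theorem~\ref{thm:main} be chosen to intersect a given torsion-free convex-cocompact subgroup trivially? Can it be chosen so that $\MCG(\Sigma)/M$ is a torsion group?
\end{question}

\subsection*{Outline of proofs}
The starting point is that, measured in nilpotent quotients, the mapping class group grows more slowly than the surface group. The ranks of the lower central quotients of $\pi$ are asymptotic to $\lambda^d/d$, where $\lambda=g+\sqrt{g^2-1}$. An elementary count bounds the ranks of the quotients of the Johnson filtration by a multiple of $\lambda^d/d^2$. Using Hain's theorem that the Johnson Lie algebra is generated in degree one \cite{Hain}, we turn this polynomial saving into an exponential one (Proposition~\ref{prop:gap}).

The gap provides a finite-index subgroup of $\MCG(\Sigma)$ whose generators are so deep in the filtration that we can force them all to act trivially on a quotient of $\pi$, while staying within the Golod--Shafarevich inequality. There is enough room left to make the subsurface subgroups finite and the quotient torsion, as in Golod's examples \cite{Golod}. This proves Theorem~\ref{thm:surface}. Quotients of a surface group by relations invariant under a monodromy group were considered by Bogomolov and Katzarkov \cite{BK}.

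For Theorem~\ref{thm:main} we use, as Grossman did \cite{Grossman}, the outer action of $\MCG(\Sigma)$ on finite characteristic quotients of $\pi$. The action on $Q$ is finite, so we enlarge $Q$ by one layer of mod $p$ homology. If the action were still finite, we would obtain a finitely supported cocycle on an infinite cover of a finite complex. Two distant translates of this cocycle define a map to $\Z/p*\Z/p$, a device due to Lackenby \cite{Lackenby}. That map yields a \emph{rational} cohomology class vanishing on all non-filling loops, in contradiction with \cite{BPS}.

\section{Preliminaries}

We regard $\MCG(\Sigma)$ as a subgroup of index $2$ in $\Out(\pi)$, and identify $\pi$ with $\Inn(\pi)$.

\subsection{Subsurface subgroups}
Subsurface subgroups are free of rank at most $2g-1$. They are permuted by $\Aut(\pi)$ with finitely many orbits.

\begin{lem}\label{lem:reducible}
Let $P$ be a quotient of $\pi$ by a characteristic subgroup. If every subsurface subgroup has finite image in $P$, then every reducible subgroup of $\MCG(\Sigma)$ has finite image in $\Out(P)$.
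\end{lem}

\begin{proof}
After passing to a subgroup of finite index, we may assume that the reducible subgroup preserves an oriented curve $\alpha$. Represent its elements by homeomorphisms fixing $\alpha$ pointwise, and put the basepoint on $\alpha$.

If $\alpha$ separates, the resulting automorphisms preserve the fundamental groups of both sides, and these generate $\pi$. Otherwise, cut along $\alpha$ to obtain a surface $Y$ with two copies $o_\pm$ of the basepoint. Let $A=\pi_1(Y,o_+)$ and let $t\in\pi$ be represented by a path in $Y$ from $o_+$ to $o_-$. Then $\pi=\langle A,t\rangle$, and the automorphisms preserve both $A$ and $At$.

In either case $P$ is generated by a finite set that all of these automorphisms preserve. So they induce only finitely many automorphisms of $P$.
\end{proof}

The following is a weak form of the theorem of \cite{BPS}, which allows one to use only loops contained in three-holed spheres.

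\begin{thm}[Boggi--Putman--Salter]\label{thm:BPS}
If $\pi'\leq\pi$ has finite index, then $H_1(\pi';\Q)$ is spanned by the classes of those elements of $\pi'$ that are non-filling in $\pi$.
\end{thm}

\subsection{The Golod--Shafarevich inequality}
For a finitely generated group $G$, let $I$ be the augmentation ideal of $\F_p[G]$, and let
$$D_d(G)=\{x\in G: x-1\in I^d\}$$
be the $d$-th Zassenhaus subgroup. We use the following standard facts; see \cite{DDMS}. The subgroups $D_d(G)$ have $p$-power index, and every homomorphism to a finite $p$-group kills one of them. A homomorphism $G\to G'$ maps $D_d(G)$ into $D_d(G')$, and onto it if the homomorphism is surjective. The subgroup $D_d(G)$ contains the $d$-th term $\gamma_d(G)$ of the lower central series, and $D_{p^k}(G)$ contains all $p^k$-th powers. Finally, $D_d(G)/D_{d+1}(G)$ embeds in $I^d/I^{d+1}$, so it is generated by at most $k^d$ elements if $G$ is generated by $k$ elements.

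The standard presentation of $\pi$ has $2g$ generators and one relator, which lies in $D_2$ of the free group. So the Golod--Shafarevich theorem \cite{GS} (see \cite{Ershov}) takes the following form.

\begin{thm}\label{thm:GS}
Let $w_1,w_2,\dots$ be elements of $\pi$, with $w_i\in D_{d_i}(\pi)$. Suppose that for some $\tau\in(0,1)$ we have
$$1-2g\tau+\tau^2+\sum_i\tau^{d_i}<0.$$
Then the pro-$p$ completion of $\pi/\langle\!\langle w_1,w_2,\dots\rangle\!\rangle$ is infinite.
\end{thm}

We call $\sum\tau^{d_i}$ the \emph{cost} of the relators $w_i$. The roots of $1-2gt+t^2$ are $\lambda$ and $\lambda^{-1}$, where
$$\lambda=g+\sqrt{g^2-1}>2g-1.$$
Thus any $\tau\in(\lambda^{-1},1)$ allows relators of some positive total cost.

Say that $\phi\in\Aut(\pi)$ is \emph{$d$-deep} if it acts trivially on $\pi/D_{d+1}(\pi)$. In particular, $\phi$ is $1$-deep exactly when it acts trivially on $H_1(\pi;\F_p)$.

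\begin{lem}\label{lem:powers}
If $\phi$ is $1$-deep, then $\phi^{p^k}$ is $p^k$-deep.
\end{lem}

\begin{proof}
The linear operator $\phi-1$ on $\F_p[\pi]$ maps $I^j$ into $I^{j+1}$ for all $j$. Hence, for $x\in\pi$,
$$\phi^{p^k}(x)-x=(\phi-1)^{p^k}(x-1)\in I^{p^k+1}.\qedhere$$
\end{proof}

\subsection{The Johnson filtration}
Let $\mathfrak p=\bigoplus_{d\geq1}\mathfrak p_d$ be the graded Lie algebra with $\mathfrak p_d=(\gamma_d(\pi)/\gamma_{d+1}(\pi))\otimes\Q$. By Labute \cite{Labute}, it is presented by generators $a_1,b_1,\dots,a_g,b_g$ of degree one and the relation $\sum[a_i,b_i]=0$, and
$$\prod_{d\geq1}(1-t^d)^{\dim\mathfrak p_d}=1-2gt+t^2.$$
Taking logarithms gives $\sum_{e\mid d}e\dim\mathfrak p_e=\lambda^d+\lambda^{-d}$, whence
\begin{equation}\label{eq:witt}
\dim\mathfrak p_d=\frac{\lambda^d}{d}+O(\lambda^{d/2}).
\end{equation}

Let $J_d$ be the kernel of $\MCG(\Sigma)\to\Out(\pi/\gamma_{d+1}(\pi))$. So $J_1$ is the Torelli group, and every element of $J_d$ is represented by a $d$-deep automorphism. We have $[J_d,J_e]\leq J_{d+e}$, so
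$$\mathfrak j=\bigoplus_{d\geq1}(J_d/J_{d+1})\otimes\Q$$
is a graded Lie algebra.

\begin{thm}\label{thm:johnson}\
\begin{enumerate}
\item\label{item:embed} The Lie algebra $\mathfrak p$ has trivial centre. Each $J_d/J_{d+1}$ is free abelian of finite rank, and the Johnson homomorphism embeds it in the space of degree $d$ derivations of $\mathfrak p$ modulo inner ones \cite{Asada,BL}.
\item\label{item:hain} The Lie algebra $\mathfrak j$ is generated by its elements of degree one \cite{Hain}.
\end{enumerate}
\end{thm}

Item~\eqref{item:hain}, which uses $g\geq3$, is also discussed in the survey \cite{HainSurvey}.

\section{Mapping class group lemmas}

\subsection{A gap between growth rates}
Write $r_d$ for the rank of $J_d/J_{d+1}$.

\begin{prop}\label{prop:gap}
There are constants $C$ and $1\leq\rho<\lambda$ such that $r_d\leq C\rho^d$ for all $d$.
\end{prop}

\begin{proof}
A derivation of $\mathfrak p$ of degree $d$ is the same as an element of the kernel of the linear map
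$$\Hom(\mathfrak p_1,\mathfrak p_{d+1})\to\mathfrak p_{d+2},\qquad f\mapsto\sum_i\big([f(a_i),b_i]+[a_i,f(b_i)]\big).$$
This map is onto, because $\mathfrak p_{d+2}=[\mathfrak p_1,\mathfrak p_{d+1}]$. The inner derivations of degree $d$ form a copy of $\mathfrak p_d$. So Theorem~\ref{thm:johnson}.\eqref{item:embed}, equation~\eqref{eq:witt} and the identity $2g\lambda=\lambda^2+1$ give
\begin{align*}
r_d&\leq 2g\dim\mathfrak p_{d+1}-\dim\mathfrak p_{d+2}-\dim\mathfrak p_d\\
&=\lambda^d\left(\frac{\lambda^2+1}{d+1}-\frac{\lambda^2}{d+2}-\frac1d\right)+O(\lambda^{d/2})\\
&=\lambda^d\left(\frac{\lambda^2}{(d+1)(d+2)}-\frac1{d(d+1)}\right)+O(\lambda^{d/2}).
\end{align*}
In particular, $\sum_d r_d\lambda^{-d}$ converges.

Let $u_d$ be the dimension of the degree $d$ part of the universal enveloping algebra of $\mathfrak j$. By the Poincar\'e--Birkhoff--Witt theorem,
$$\sum_{d\geq0}u_d\lambda^{-d}=\prod_{d\geq1}(1-\lambda^{-d})^{-r_d}<\infty.$$
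Hence $u_e<\lambda^e$ for some $e\geq1$. By Theorem~\ref{thm:johnson}.\eqref{item:hain}, the enveloping algebra is generated in degree one, so $u_{d+d'}\leq u_du_{d'}$ for all $d,d'$. Setting $\rho=\max\{1,u_e^{1/e}\}$, we obtain $r_d\leq u_d\leq C\rho^d$ for a suitable $C$.
\end{proof}

For the rest of the paper, fix a real number $\tau$ with
\begin{equation}\label{eq:tau}
\lambda\tau>1,\qquad\rho\tau<1,\qquad(2g-1)\tau<1.
\end{equation}
This is possible because $\rho$ and $2g-1$ are both less than $\lambda$.

\subsection{Deep generators for a subgroup of finite index}

\begin{prop}\label{prop:generators}
For every $\epsilon>0$ there are $\phi_1,\dots,\phi_n\in\Aut(\pi)$ and positive integers $d_1,\dots,d_n$ such that:
\begin{enumerate}
\item $\phi_i$ is $d_i$-deep, and $\sum_i\tau^{d_i}<\epsilon$;
\item the outer classes of the $\phi_i$ generate a finite-index subgroup of $\MCG(\Sigma)$.
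\end{enumerate}
\end{prop}

\begin{proof}
For each $d$, choose $B_d\subset J_d$ mapping bijectively to a basis of $J_d/J_{d+1}$. By Proposition~\ref{prop:gap} and \eqref{eq:tau}, there is $D\geq2$ with $\sum_{d\geq D}r_d\tau^d<\epsilon/3$.

Choose $\psi_1,\dots,\psi_s\in\MCG(\Sigma)$ consisting of lifts of generators of the finitely generated nilpotent group $J_1/J_D$, together with lifts of the root elements $x_\alpha(p)\in\Sp_{2g}(\Z)$, one for each root $\alpha$. Every $\psi_i$ acts trivially on $H_1(\pi;\F_p)$. Choose $k$ with $s\tau^{p^k}<\epsilon/3$, and set
$$K=\big\langle J_D,\ \psi_1^{p^k},\dots,\psi_s^{p^k}\big\rangle.$$
By a theorem of Tits \cite{Tits}, for any positive integer $\ell$ the elements $x_\alpha(\ell)$ generate a finite-index subgroup of $\Sp_{2g}(\Z)$. So $K$ has finite-index image in $\MCG(\Sigma)/J_1$. Also $(K\cap J_1)/J_D$ has finite index in $J_1/J_D$, since it contains a positive power of each generator of this nilpotent group. Therefore $K$ has finite index in $\MCG(\Sigma)$.

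It follows that $K$ is finitely generated. Hence it is generated by the $\psi_i^{p^k}$ and finitely many elements $\eta_1,\dots,\eta_t$ of $J_D$. Choose $m>D$ with $t\tau^m<\epsilon/3$. Each $\eta_j$ is the product of a word in $B_D\cup\dots\cup B_{m-1}$ and an element $\eta_j'\in J_m$. So $K$ is generated by:
\begin{itemize}
\item the sets $B_d$ for $D\leq d<m$, whose elements have $d$-deep representatives;
\item the elements $\psi_i^{p^k}$, which have $p^k$-deep representatives by Lemma~\ref{lem:powers};
\item the elements $\eta_j'$, which have $m$-deep representatives.
\end{itemize}
Each of the three families contributes less than $\epsilon/3$ to the sum in the statement.
\end{proof}

\section{Torsion quotients of surface groups}

We first construct a quotient that is invariant under a subgroup of finite index.

\begin{prop}\label{prop:quotient}
There are a finite-index subgroup $K\leq\MCG(\Sigma)$, an infinite pro-$p$ group $G$ with trivial centre, and a homomorphism $q:\pi\to G$ with dense image, such that:
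\begin{enumerate}
\item $q(\pi)$ is a torsion group;
\item $q(A)$ is finite for every subsurface subgroup $A$;
\item\label{item:inner} for each $\phi\in\Gamma_K$ there is $z\in q(\pi)$ with $q(\phi(x))=zq(x)z^{-1}$ for all $x\in\pi$.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{eq:tau}, the number $\epsilon=(2g\tau-\tau^2-1)/3$ is positive. We impose three families of relators, each of cost less than $\epsilon$.

Apply Proposition~\ref{prop:generators} with $\epsilon/2g$ in place of $\epsilon$. This gives automorphisms $\phi_i$, whose outer classes generate a finite-index subgroup $K$. Let $x_1,\dots,x_{2g}$ be the standard generators of $\pi$. The first family consists of the elements $\phi_i(x_j)x_j^{-1}\in D_{d_i+1}(\pi)$. Its cost is at most $2g\sum\tau^{d_i}<\epsilon$.

Let $A_1,\dots,A_s$ represent the $\Gamma_K$-orbits of subsurface subgroups. By \eqref{eq:tau}, there is $m$ with
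$$s\sum_{d\geq m}(2g-1)^d\tau^d<\epsilon.$$
For each $i$ and each $d\geq m$, choose at most $(2g-1)^d$ elements of $D_d(A_i)\leq D_d(\pi)$ that generate $D_d(A_i)$ modulo $D_{d+1}(A_i)$. These form the second family.

Finally, enumerate $\pi$ as $y_1,y_2,\dots$ and choose integers $k_i$ with $\sum_i\tau^{p^{k_i}}<\epsilon$. The third family consists of the elements $y_i^{p^{k_i}}$.

By Theorem~\ref{thm:GS}, the quotient of $\pi$ by all of these relators has infinite pro-$p$ completion. Like every infinite finitely generated pro-$p$ group, this completion has a quotient $G$ that is \emph{just infinite}: it is infinite, and its nontrivial closed normal subgroups have finite index. Let $q:\pi\to G$ be the natural map.

The third family makes $q(\pi)$ torsion. If the centre of $G$ were nontrivial, it would have finite index. Then $q(\pi)$ would be a finitely generated, virtually abelian torsion group, hence finite, whereas it is dense in $G$. So the centre is trivial.

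The first family gives $q\circ\phi_i=q$. The automorphisms satisfying the condition in \eqref{item:inner} form a subgroup containing $\pi$ and the $\phi_i$, so this subgroup contains $\Gamma_K$.

In any continuous finite quotient of $G$, the group $D_d(A_i)$ has trivial image for large $d$. By the second family and downward induction on $d$, so does $D_m(A_i)$. Hence $q(D_m(A_i))$ is trivial and $q(A_i)$ is finite. By \eqref{item:inner}, the image of any subsurface subgroup is conjugate to some $q(A_i)$.
\end{proof}

We now prove Theorem~\ref{thm:surface}, with an addition that is needed in Section~\ref{sec:closed}.

\begin{thm}\label{thm:precise}
There are characteristic subgroups $N_1\geq N_2\geq\cdots$ of $\pi$, each of $p$-power index, such that $N=\bigcap N_m$ satisfies the conclusions of Theorem~\ref{thm:surface}, and the pro-$p$ group $\bar Q=\varprojlim\pi/N_m$ has trivial centre.
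\end{thm}

\begin{proof}
Let $K$ and $q:\pi\to G$ be as in Proposition~\ref{prop:quotient}. Write $\Aut(\pi)$ as a disjoint union of cosets $\Gamma_K\psi_1,\dots,\Gamma_K\psi_s$, and put $q_i=q\circ\psi_i$. Let $U_1\geq U_2\geq\cdots$ be a neighbourhood basis of the identity in $G$ consisting of open normal subgroups, and define
$$N_m=\bigcap_{i=1}^s q_i^{-1}(U_m).$$
By Proposition~\ref{prop:quotient}.\eqref{item:inner}, precomposition with any automorphism of $\pi$ permutes the $q_i$ up to conjugation in $G$. So $N_m$ is characteristic, and it has $p$-power index.

The map $(q_1,\dots,q_s)$ identifies $Q=\pi/N$ with a subgroup of $q(\pi)^s$, and $\bar Q$ with its closure in $G^s$. Each coordinate projection maps $Q$ onto $q(\pi)$ and $\bar Q$ onto $G$. Therefore $Q$ is infinite, residually $p$ and torsion, and $\bar Q$ has trivial centre. So does its dense subgroup $Q$. Each $\psi_i$ permutes the subsurface subgroups, so these have finite image in $Q$.

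It remains to show that the outer action is finite. Let $\Gamma$ be the intersection of the conjugates of $\Gamma_K$ in $\Aut(\pi)$, and let $E$ be its image in $\Aut(Q)$. Each element of $\Gamma$ acts on each coordinate of $Q\leq q(\pi)^s$ by an inner automorphism of $q(\pi)$. Thus $E$ embeds in $\Inn(q(\pi))^s$, and is a torsion group.

Let $E_i$ be the normal subgroup of $E$ acting trivially on the $i$-th coordinate. Then $\bigcap E_i$ is trivial. Moreover $E=E_i\cdot\Inn(Q)$, because $Q$ projects onto $q(\pi)$. The iterated commutator
$$[\cdots[[E_1,E_2],E_3],\dots,E_s]$$
therefore maps onto $\gamma_s(E/\Inn(Q))$, while being contained in $\bigcap E_i$. So $E/\Inn(Q)$ is nilpotent. It is also finitely generated and torsion, hence finite. As $\Gamma$ has finite index in $\Aut(\pi)$, we are done.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torsion}]
The image of $\Gamma_H$ in $\Aut(Q)$ contains $\Inn(Q)\cong Q$ with finite index. So it is infinite, residually finite and torsion.

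The pure mapping class group of a punctured surface of genus $g$ surjects onto $\Gamma_{\MCG(\Sigma)}$, by forgetting all punctures but one. It therefore has an infinite residually finite torsion quotient. Intersecting the finitely many conjugates of the kernel gives such a quotient of the full mapping class group.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:homology}]
The images in $Q$ of subsurface subgroups are finite, and lie in finitely many $\Aut(\pi)$-orbits. So for all large $m$ they all inject into $\pi/N_m$. For such $m$, every non-filling element of $N_m$ lies in $N$. The group $N_m/N$ is nontrivial and residually $p$, so it surjects onto $\Z/p$. This gives a nonzero class in $H^1(N_m;\F_p)$ vanishing on all non-filling elements. Infinitely many of the $N_m$ are distinct, since $Q$ is infinite.
\end{proof}

\section{Quotients of closed mapping class groups}\label{sec:closed}

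Keep the notation of Theorem~\ref{thm:precise}. Set
$$N'=[N,N]N^p,\qquad N_m'=[N_m,N_m]N_m^p,$$
where the exponent denotes the subgroup generated by $p$-th powers. These subgroups are characteristic in $\pi$, and $\pi/N_m'$ is a finite $p$-group. Define
$$M_m=\ker\big(\MCG(\Sigma)\to\Out(\pi/N_m')\big),\qquad M=\bigcap_m M_m.$$
The $M_m$ form a descending sequence of normal congruence subgroups. The main point is the following.

\begin{prop}\label{prop:infinite}
The subgroup $M$ has infinite index in $\MCG(\Sigma)$.
\end{prop}

\begin{proof}
Suppose not. By Theorem~\ref{thm:surface}.\eqref{item:outer}, there is then a finite-index subgroup $K\leq\MCG(\Sigma)$ that is contained in $M$ and has trivial image in $\Out(Q)$. Since $Q$ has trivial centre, there is a homomorphism
$$\theta:\Gamma_K\to Q$$
such that each $\phi\in\Gamma_K$ acts on $Q$ as conjugation by $\theta(\phi)$. On $\pi$ it is the quotient map, so $\Gamma_K=\pi\cdot\ker\theta$. We view the group algebra $\F_p[Q]$ as a $\Gamma_K$-module through $\theta$.

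\begin{claim}\label{claim:trivial}
For every $m$, the group $\ker\theta$ acts trivially on $N_m/N_m'=H_1(N_m;\F_p)$.
\end{claim}

\begin{proof}
Let $\phi\in\ker\theta$. Since $K\leq M$, it acts on each finite group $\pi/N_m'$ by an inner automorphism. By compactness, there is a single $z\in\varprojlim\pi/N_m'$ that induces all of these. As $\phi$ acts trivially on $Q$, the image of $z$ in $\bar Q$ is central, and therefore trivial. So the image of $z$ in $\pi/N_m'$ lies in the abelian group $N_m/N_m'$, and centralises it.
\end{proof}

\begin{claim}\label{claim:cocycle}
There is a class in $H^1(\Gamma_K;\F_p[Q])$ whose restriction to $N$ is nonzero.
\end{claim}

\begin{proof}
The group $Q$ is finitely generated, infinite and torsion, so it has one end by Stallings' theorem \cite{Stallings}. Hence $H^1(Q;\F_p[Q])=0$. By the inflation--restriction sequence, restriction is an injection
\begin{equation}\label{eq:restriction}
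H^1(\pi;\F_p[Q])\hookrightarrow\Hom(N,\F_p[Q]).
\end{equation}
By Poincar\'e duality and Shapiro's lemma, $H^1(\pi;\F_p[Q])\cong H_1(N;\F_p)$. This is nonzero, since $N$ is a nontrivial subgroup of infinite index in $\pi$, and hence a nontrivial free group. Let $c:\pi\to\F_p[Q]$ be a cocycle representing a nonzero class.

Let $\phi\in\ker\theta$ and $x\in N$. The reduction of $c$ to $\F_p[\pi/N_m]$ restricts to a homomorphism on $N_m$, which factors through $N_m/N_m'$. By Claim~\ref{claim:trivial}, the elements $c(\phi(x))$ and $c(x)$ have the same image in $\F_p[\pi/N_m]$. This holds for every $m$, and both elements have finite support, so they are equal. By \eqref{eq:restriction}, the cocycles $c\circ\phi$ and $c$ are cohomologous. Thus the class of $c$ is invariant under $\ker\theta$, and hence under $K=\Gamma_K/\pi$.

Since $Q$ is infinite, $H^0(\pi;\F_p[Q])=0$. The five-term exact sequence for $\pi\leq\Gamma_K$ then shows that restriction is an isomorphism
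$$H^1(\Gamma_K;\F_p[Q])\to H^1(\pi;\F_p[Q])^K.$$
So the class of $c$ extends to $\Gamma_K$, and it is nonzero on $N$ by \eqref{eq:restriction}.
\end{proof}

\begin{claim}\label{claim:free_product}
For some $m$ there is a homomorphism $\chi:N_m\to\Z/p*\Z/p$ with infinite image that sends every non-filling element of $N_m$ to an element of finite order.
\end{claim}

\begin{proof}
The group $\Gamma_K$ is finitely presented. Let $X$ be a finite presentation complex for it, and let $\widetilde X$ be the cover corresponding to $\ker\theta$, with deck group $Q$. Let $X_m$ be the quotient of $\widetilde X$ by $N_m/N$. This is a finite regular cover of $X$, and $\pi_1(X_m)\cap\pi=N_m$. Distances will be measured in $1$-skeleta.

Recall that $H^1(\Gamma_K;\F_p[Q])$ is the first compactly supported cohomology group of $\widetilde X$ with coefficients in $\F_p$. So Claim~\ref{claim:cocycle} provides a cellular $1$-cocycle $\alpha$ on $\widetilde X$ with finite support, and an edge loop $\gamma$ in $\widetilde X$, freely homotopic to an element of $N$, with $\alpha(\gamma)\neq0$. Let $B$ be a finite subgraph containing $\gamma$ and the support of $\alpha$.

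Let $A_1,\dots,A_s$ represent the $\Gamma_K$-conjugacy classes of subsurface subgroups. Represent the inclusion of $A_i$ in $\Gamma_K$ by a cellular map $R_i\to X$ from a finite graph. Since $\theta(A_i)$ is finite, each elevation of this map to $\widetilde X$ has finite domain, and there are finitely many elevations up to translation. So there is $L$ that bounds the diameter of the image of each elevation, and also the diameter of the boundary of each $2$-cell of $\widetilde X$. The same bound holds in every $X_m$.

As $Q$ is infinite, there is $y\in Q$ with $d(B,yB)>L$. As the subgroups $N_m/N$ have trivial intersection, we can choose $m$ so that $B\cup yB$ embeds in $X_m$, and the images $B_1,B_2$ of $B,yB$ are still at distance greater than $L$. Push $\alpha$ and $y\alpha$ forward to $X_m$ by summing over preimages. This gives cocycles $\alpha_1$ and $\alpha_2$, supported in $B_1$ and $B_2$ respectively.

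Let $a$ and $b$ generate the two factors of $\Z/p*\Z/p$. Label each oriented edge $e$ of $X_m$ by $a^{\alpha_1(e)}b^{\alpha_2(e)}$; at most one of the two exponents is nonzero. The boundary of a $2$-cell meets at most one of $B_1$ and $B_2$, so its label is trivial by the cocycle condition. Reading labels therefore defines a homomorphism $\pi_1(X_m)\to\Z/p*\Z/p$. Let $\chi$ be its restriction to the normal subgroup $N_m$.

The images in $X_m$ of $\gamma$ and $y\gamma$ are freely homotopic to elements of $N_m$. Their labels are nontrivial powers of $a$ and $b$ respectively. So $\chi(N_m)$ contains a conjugate of each free factor, and is infinite.

Finally, a non-filling element of $N_m$ lies in a $\Gamma_K$-conjugate of some $A_i$. It is therefore freely homotopic in $X_m$ to a loop in the image of an elevation of $R_i$. That loop meets at most one of $B_1$ and $B_2$, so its label is a power of $a$ or a power of $b$.
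\end{proof}

The group $\chi(N_m)$ is infinite and virtually free. Hence $N_m$ has a finite-index subgroup $\pi'$ such that $\chi(\pi')$ is a nontrivial free group. Every non-filling element of $\pi'$ maps to an element of finite order in this free group, and so maps trivially. Composing $\chi$ with a surjection $\chi(\pi')\to\Z$ gives a nonzero class in $H^1(\pi';\Q)$ that vanishes on all non-filling elements. This contradicts Theorem~\ref{thm:BPS}.
\end{proof}

We can now deduce the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The subgroup $M$ is normal and is an intersection of congruence subgroups, so it is separable. It has infinite index by Proposition~\ref{prop:infinite}.

Let $A$ be a subsurface subgroup. By Theorem~\ref{thm:surface}.\eqref{item:subsurface}, $A\cap N$ has finite index in $A$, so it is finitely generated. Its image in the elementary abelian $p$-group $N/N'$ is therefore finite. Thus $A$ has finite image in $\pi/N'$. By Lemma~\ref{lem:reducible}, every reducible subgroup has finite image in $\Out(\pi/N')$. Since $N'\leq N_m'$ for all $m$, the kernel of $\MCG(\Sigma)\to\Out(\pi/N')$ is contained in $M$. So reducible subgroups have finite image in $\MCG(\Sigma)/M$.

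The automorphisms of a finite $p$-group that act trivially on its Frattini quotient form a $p$-group. Hence the kernel of the action of $\MCG(\Sigma)$ on $H_1(\pi;\F_p)$ maps to a $p$-group in each $\MCG(\Sigma)/M_m$. Its image in $\MCG(\Sigma)/M$ is then a residually $p$ subgroup of finite index.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:reducibles}]
There are finitely many orbits of multicurves, and their stabilisers have finite image in $\MCG(\Sigma)/M$. For large $m$, these finite images all inject into $\MCG(\Sigma)/M_m$. Take $K=M_m$ for such an $m$. Then every reducible element of $K$ lies in $M$, and hence in every $M_j$. By Proposition~\ref{prop:infinite}, infinitely many of the $M_j$ are distinct.
\end{proof}

\end{document}
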